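\documentclass[12pt,centertags]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathsf V}\newcommand{\var}{\varepsilon}
\DeclareMathOperator{\sign}{sign}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{Transcendental limits of $\eta$-invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cheeger and Gromov showed that the $\eta$-invariants of a closed manifold
converge along any volume collapse with bounded covering geometry. They
conjectured that the limit is rational, and Rong proved this in dimension
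three. We disprove the conjecture in every dimension $4k-1\geq 15$, where
the limit can be transcendental. The proof combines a self-similar
Hermitian form over a group ring with surgeries that are invariant under
local torus actions and have arbitrarily small volume.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Liu and Ma \cite{LM20,LM26} have shown that equivariant $\eta$-invariants
and $\eta$-forms localize to the fixed point set of a torus action, up to a
rational function with integral coefficients. When there are no fixed
points, only the rational function remains \cite[Th.~0.7]{LM26}. Compatible
local torus actions without fixed points form an F-structure of positive
rank, and these structures characterize collapse with bounded curvature
\cite{CG86}. In that setting the rationality of $\eta$ is the subject of a
conjecture of Cheeger and Gromov. We show here that the conjecture is false.

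Let $M$ be a closed oriented manifold of dimension $4k-1$. Let $\eta(M,g)$
be the Atiyah--Patodi--Singer invariant of the signature operator, and
$\eta_{(2)}(M,g)$ its von Neumann analogue for a given normal covering.
A sequence of metrics $g_j$ is a \textbf{volume collapse with bounded
covering geometry} if
\begin{equation}\label{eq:bcg}
|\sec(g_j)|\leq 1,\qquad \operatorname{inj}(\widetilde M,g_j)\geq 1,\qquad
\vol(M,g_j)\to0,
\end{equation}
where $\widetilde M$ is the universal covering.

\begin{thm}[Cheeger--Gromov \cite{CG85a,CG85b}]\label{thm:CG}
The number $\rho(M)=\eta(M,g)-\eta_{(2)}(M,g)$ does not depend on $g$. If
$|\sec(g)|\leq1$ and the covering has injectivity radius at least $1$, then
$|\eta_{(2)}(M,g)|\leq C_k\vol(M,g)$.
\end{thm}

Under \eqref{eq:bcg}, the numbers $\eta(M,g_j)$ therefore converge to an
invariant of $M$, the \textbf{limiting $\eta$-invariant}. Cheeger and Gromov
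conjectured that it is always rational; see \cite{Ro93} and
\cite[\S1d]{Ro02}. Rong \cite{Ro93} proved this in dimension three by
constructing an F-structure with $\pi_1$-injective orbits, and applied it to
the signatures of complete four-manifolds \cite{Ro95}. In higher dimensions,
Cheeger and Rong \cite{CR95} obtained such a structure when the diameter and
the torsion of $\pi_1$ are bounded.

We prove the following theorem.

\begin{thm}\label{thm:main}
There is a positive integer $m_0$ with the following property. For every
$k\geq4$ and every recursive set $I$ of positive integers, there is a closed
connected oriented smooth manifold $M^{4k-1}$ with metrics $g_j$ satisfying
\eqref{eq:bcg} and
\[
\lim_{j\to\infty}\eta(M,g_j)=m_0\sum_{i\in I}4^{-2^i}.
\]
\end{thm}

If $I$ is the set of squares, the sum is a Liouville number.

\begin{cor}
In every dimension $4k-1\geq15$ there is a closed manifold whose limiting
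$\eta$-invariant is transcendental.
\end{cor}

Our fundamental groups have finite subgroups of unbounded order. We make no
claim about groups with bounded torsion, or about dimensions $7$ and $11$.

The difficulty is that all the metrics must live on one manifold. We obtain
an $11$-manifold $N$ from a product $S^1\times Y$ by surgery along a
Hermitian matrix with the required $L^2$-signature. After inverting $2$, and
up to forms that come from finite groups, this matrix can be rewritten on
the invariants of a subgroup $(\Z/q)^2$. Here $q$ is arbitrarily large, and
the new description has length polynomial in $\log q$. We realize such a
form by a bundle of tori of area $q^{-2}$, which unwrap to unit tori in the
covering. The forms that come from finite groups are realized, again with
small volume, by torus knots and further torus bundles. The resulting
manifolds are all $h$-cobordant to $N$. Multiplying by a manifold of Euler
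characteristic zero makes them diffeomorphic.

Several ingredients have a history. Computations with lamplighter groups go
back to Grigorchuk--\.Zuk \cite{GZ01} and Dicks--Schick \cite{DS02}. They led
to the irrational $L^2$-Betti numbers of Austin \cite{Au13}, and, with
Higman's embedding theorem, to those of Grabowski \cite{Gr14} and
Pichot--Schick--\.Zuk \cite{PSZ15}. Encoding a set in central commutators is
an idea of P.~Hall. Changing $\rho$ by tying a knot along a curve is taken
from Cochran--Orr--Teichner \cite{COT04}. For the gluing of degenerate forms,
compare Crowley--Sixt \cite{CS11}.

Section \ref{s1} contains the algebra. Section \ref{s2} constructs the
surgeries of small volume. Section \ref{s3} identifies the manifolds that
they produce and proves Theorem \ref{thm:main}.

\medskip
\noindent\textbf{Notations.}
Put $R=\Z[1/2]$. A \emph{form} is a Hermitian form, possibly degenerate, on
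a finitely generated projective module over a group ring with involution
$g\mapsto g^{-1}$. A matrix is \emph{even} if it equals $S+S^*$ for some
$S$. We write $H=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$,
with blocks of any order. If a self-adjoint idempotent $p$ commutes with a
Hermitian matrix $A$, then $Ap$ is a form on the image of $p$. For a finite
group $E$, put $P_E=|E|^{-1}\sum_{g\in E}g$. For $m<0$, the sum
$\lambda^{\oplus m}$ means $(-\lambda)^{\oplus|m|}$.

The group $\pi$ is defined in Section \ref{s11}. We write
$\lambda\approx\lambda'$ if two forms become isometric over $R\pi$ after
adding hyperbolic forms. This relation preserves the $L^2$-signature
$\sign_{(2)}$. Suppose that $\mathcal I$ is a finitely generated projective
isotropic submodule of an even form on $K$, and that $K\to\mathcal I^*$ is
onto. Then the form is the sum of a hyperbolic form and the form on
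$\mathcal I^\perp/\mathcal I$, which we call its \emph{reduction along
$\mathcal I$}. The same holds for skew-Hermitian forms.

The set $I$ is fixed throughout. Constants $C$ are independent of the
parameters $n,q,\kappa,\delta$ and of the knots used below.

\section{Hermitian forms}\label{s1}

We define the groups in Section \ref{s11} and treat forms over finite
subgroups in Section \ref{s12}. Sections \ref{s13} and \ref{s14} construct a
matrix with the required signature. Section \ref{s15} moves it to the
invariants of a large finite subgroup.

\subsection{The groups}\label{s11}

Let $F$ be the free group on $\gamma_0,\gamma_1$, and let $\deg:F\to\Z$ send
both generators to $1$. Put
\[
w_i=\prod_{l=0}^{i-1}\gamma_0^{2^l-1}\gamma_1,\qquad
\mathcal W=\{w_i:i\in I\}.
\]
Thus $\deg w_i=2^i-1$. Let $\Lambda_0$ be generated by involutions
$z,s_j,t_j,\alpha_w,\beta_w$ ($j\in\Z$, $w\in F$), which commute except that
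\begin{equation}\label{eq:oracle}
\alpha_w\beta_v=z\,\beta_v\alpha_w\quad\text{if }wv^{-1}\notin\mathcal W.
\end{equation}
It is a central extension by $\langle z\rangle\cong\Z/2$ of the elementary
abelian group that has the other generators as a basis. In particular it is
locally finite. Define $\Lambda=\Lambda_0\rtimes F$ by making $z$ central and
setting, for $v\in F$,
\[
v^{-1}s_jv=s_{j+\deg v},\quad v^{-1}t_jv=t_{j+\deg v},\quad
v^{-1}\alpha_wv=\alpha_{wv},\quad v^{-1}\beta_wv=\beta_{wv}.
\]
This group is finitely generated and has solvable word problem. We extend
$\deg$ by zero on $\Lambda_0$, and write $\alpha,\beta$ for the generators
indexed by the identity.

Let $\V$ be Thompson's group of prefix replacements of binary sequences. It
has solvable word problem and a classifying space $B\V$ with finite skeleta
\cite{Br87}. It contains the group of all permutations of the first $l$
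digits' $2^l$ values, for each $l$. Let $z'\in\V$ change the first digit. By
its regular action, any finite $2$-group embeds in $\V$ so that a prescribed
involution goes to $z'$. Put $G=\Lambda\times\V$.

\begin{lemma}\label{lem:group}
There is a finitely presented group $\Gamma\supset G$ in which each of the
following monomorphisms is given by a conjugation:
\begin{enumerate}
\item[(a)] the two endomorphisms $s_j\mapsto zs_j$ and
$s_j\mapsto s_js_{j+1}$ of $G$, which fix $\V$ and all other generators of
$\Lambda$;
\item[(b)] the automorphism $(g,g')\mapsto(g,\zeta^{\deg g}g')$ of
$\Lambda\times E$, for $E\subset\V$ finite and $\zeta$ central in $E$;
\item[(c)] any isomorphism between finite subgroups of $G$.
\end{enumerate}
There is also a finite $3$-complex $\mathcal K$ with
$\pi_1\mathcal K=\Gamma$ such that:
\begin{enumerate}
\item[(d)] if $T$ is a connected complex of dimension at most $3$, any
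homomorphism $\pi_1T\to G$ whose $\Lambda$-component factors through a free
group is induced by a map $T\to\mathcal K$.
\end{enumerate}
\end{lemma}

\begin{proof}
The maps (a)--(c) form a recursively enumerable family with finitely
generated domains. The HNN extension of $G$ with one stable letter for each
of them is recursively presented. By Higman's theorem \cite{Hi61}, it embeds
in a finitely presented group $\Gamma$.

Let $\mathcal B$ be a finite wedge of circles whose fundamental group maps
onto $\Lambda$. A homomorphism as in (d) lifts to
$\pi_1(\mathcal B\times B\V)$. It is thus induced by a map to the finite
$3$-skeleton of this aspherical space. Attach finitely many $1$-cells and
$2$-cells to that skeleton so as to realize the homomorphism to $\Gamma$.
This gives $\mathcal K$.
\end{proof}

We set $\pi=\Z\times\Gamma$.

\subsection{Forms of finite type}\label{s12}

A form has \textbf{finite type} if it is given as a finite sum of forms
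induced from nonsingular forms over rings $RE$, with $E\subset G$ a finite
$2$-group. Let $u$ be such a summand. Let $\chi_u$ be the character of its
positive part minus that of its negative part, over $\R$. For integers
$t\geq0$ put
\[
f_u(t)=\frac1{|E|}\sum_{g\in E,\ g^{2^t}=1}\chi_u(g),
\]
and extend additively. Induction to a larger finite group preserves $f_u$,
and $f_u(0)=\sign_{(2)}u$. For $u=P_E$ we write $f_E$. Thus $f_E(t)$ is the
proportion of elements of $E$ whose order divides $2^t$.

Let $\mathcal M$ be the group of $R$-valued functions of $t$ that are
eventually equal to a constant integer. The sum above is a Galois invariant
algebraic integer, and $f_u(t)=\langle\chi_u,1\rangle$ for large $t$. Hence
$f_u\in\mathcal M$.

\begin{lemma}\label{lem:finite}
\textup{(1)} The functions $f_E$ generate $\mathcal M$.

\textup{(2)} If $u$ has finite type and $f_u=0$, then $4[u]=0$ in the Witt
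group $L_0^p(\Q\pi)$.
\end{lemma}

\begin{proof}
Since $f_Ef_{E'}=f_{E\times E'}$, the $f_E$ span a ring containing $1$. The
function $1-f_{\Z/2^{a+1}}$ vanishes for $t>a$ and equals $1/2$ at $a$. Its
powers, and induction on $a$, give all $R$-valued functions supported in
$[0,a]$. This proves (1).

For (2), Lemma \ref{lem:group}(c) lets us assume that $u$ is induced from a
single $2$-group $E$, contained by its regular action in a symmetric group
$\mathfrak S\subset\V$. Elements of $E$ of equal order are conjugate in
$\mathfrak S$. So $f_u=0$ means that $\chi_u$ induces the zero character of
$\mathfrak S$. The simple factors of $\Q\mathfrak S$ are matrix algebras over
$\Q$ with positive involution. By Morita equivalence,
$L_0^p(\Q\mathfrak S)$ is a sum of copies of the Witt group $W(\Q)$, and each
component of $[u]$ has signature zero. Such elements of $W(\Q)$ are killed
by $4$.
\end{proof}

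\subsection{Some unimodular matrices}\label{s13}

Regard a quaternion $\omega$ with integer coordinates as an integer matrix
of order $4$. For an even integer $y>0$ put
$\Omega=\left(\begin{smallmatrix}y&\omega\\ \omega^T&y\end{smallmatrix}\right)$.
By the four square theorem we can arrange that $|\omega|^2=y^2-1$. In that
case
\begin{equation}\label{eq:Omega}
2y\Omega-1=\Omega^2,
\end{equation}
and $\Omega$ is even, unimodular and positive. For $q\geq2$ a power of $2$
and $y=q^4$, it follows that
\begin{equation}\label{eq:Theta}
\Theta_q=\begin{pmatrix}2q^2&1\\1&q^2\Omega\end{pmatrix}
\end{equation}
is unimodular and positive of rank $16$. Moreover $\Theta_q-H$ is $q^2$ times
an even matrix.

Now fix $\mu=2^{24}$ and $\omega_0$ with $|\omega_0|^2=\mu^2-1$. Write a
positive word $w\in F$ as a product of blocks $\gamma_0^{l-1}\gamma_1$,
followed by $\gamma_0^{l'}$. Put
\[
y(w)=\mu^{1+\deg w},\qquad
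\omega(w)=\omega_0\prod_{\text{blocks}}(1+\mu^l\mathbf i),
\]
and let $\Omega(w)$ be the corresponding matrix. For $w=w_i$ the product of
the norms telescopes to $|\omega(w)|^2=y(w)^2-1$. With blocks of order $8$,
set
\[
\Psi(w)=\begin{pmatrix}0&1&\Omega(w)\\1&0&0\\ \Omega(w)&0&0\end{pmatrix},
\qquad h=\begin{pmatrix}1&0&0\\0&0&1\\0&1&0\end{pmatrix}.
\]

\begin{lemma}\label{lem:aut}
\textup{(1)} Both matrices $\pm\sqrt{y(w_i)}\,\Psi(w_i)-h$ are unimodular of
signature $8$.

\textup{(2)} There are integer matrices $\mathsf X_0,\mathsf X_1$ and
$\mathsf a=\mathsf a^T$ of some order $r$ such that, for every positive word
$w$, the upper left block of $\mathsf X_w^T\mathsf a\mathsf X_w$ is
$\Psi(w)$. Here $\mathsf X_w$ is obtained by substituting $\mathsf X_j$ for
$\gamma_j$.
\end{lemma}

\begin{proof}
In (1), the Schur complement of the lower hyperbolic block is
$2y\Omega-1$, so \eqref{eq:Omega} applies.

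When a letter is appended to $w$, the row vector
$(1,y(w),\omega(w),\mu^{l'}\omega(w))$ is multiplied by an integer matrix
that depends only on the letter. Taking direct sums, we can therefore write
the strictly upper triangular part of $\Psi(w)$ as
$\mathsf u\mathsf Y_w\mathsf v$, with integer matrices
$\mathsf u,\mathsf v,\mathsf Y_0,\mathsf Y_1$. Put
\[
\mathsf X_j=\diag(1_{24},\mathsf Y_j),\qquad
\mathsf a=\begin{pmatrix}0&\mathsf u\\ \mathsf u^T&0\end{pmatrix},\qquad
\iota=\begin{pmatrix}1\\ \mathsf v\end{pmatrix}.
\]
Then $\iota^T\mathsf X_w^T\mathsf a\mathsf X_w\iota=\Psi(w)$. An integral
change of basis makes $\iota$ the standard inclusion.
\end{proof}

\subsection{A doubling formula}\label{s14}

Put $\var=(1-z)(1-z')/4$ and $e_j=(1+s_j)/2$. Define matrices of order $r$ by
\begin{gather*}
\xi=32\big((1+t_0)\gamma_0\mathsf X_0+(1-t_0)\gamma_1\mathsf X_1\big),\\
a_n=64\,\xi^{*n}\alpha\mathsf a\,\xi^n,\qquad b=32(1+\beta)\diag(h,0).
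\end{gather*}
Then $e_j\xi=\xi e_{j+1}$, and $a_n$ and $b$ commute with every $e_j$. For
$n\geq0$ set
\[
A_n=\var\begin{pmatrix}(1-e_1)a_n&1-\xi^*e_0\\1-e_0\xi&(1-e_0)b\end{pmatrix},
\qquad
U_n=\var(1-e_0)(1-e_1)\begin{pmatrix}a_n&1\\1&b\end{pmatrix}.
\]
These are forms on the images of the idempotents written in front. The matrix
\[
\lambda_0=A_0+(1-\var)H
\]
has entries in $\Z G$ and is congruent to $H$ modulo $2$. In particular it is
even.

\begin{prop}\label{prop:double}
The forms $U_n$ have finite type, and
\begin{equation}\label{eq:double}
A_n^{\oplus2}\approx A_{n+1}\oplus U_n^{\oplus2}.
\end{equation}
Furthermore,
\begin{equation}\label{eq:sign}
\sign_{(2)}\lambda_0=2\sum_{i\in I}4^{-2^i}.
\end{equation}
\end{prop}

\begin{proof}
Since $e_0\xi=\xi e_1$, the idempotent $(1-e_0)(1-e_1)$ kills $e_0\xi$ on
both sides. So $U_n$ is an orthogonal summand of $A_n$. Put $p=e_0(1-e_1)$,
and reduce the complement of $U_n$ along the vectors $(0,x')$ with $x'=px'$.
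Orthogonality to these imposes $px=p\xi x$ on the first coordinate $x$. As
$\xi^*pa_n\xi=e_1(1-e_2)a_{n+1}$, the reduction is the form
\[
A'=\var\begin{pmatrix}e_1(1-e_2)a_{n+1}&e_1-\xi^*e_0e_1\\
e_1-e_0e_1\xi&e_1(1-e_0)b\end{pmatrix}
\]
on the image of $\var e_1$.

The first conjugation in Lemma \ref{lem:group}(a) takes $A'$ to the form
$A''$ in which every $e_j$ is replaced by $1-e_j$. The idempotents of $A'$
and $A''$ are orthogonal and add up to $\var$. The sum $A'+A''$ is $A_{n+1}$
with $e_j$ replaced by
\[
e_je_{j+1}+(1-e_j)(1-e_{j+1})=(1+s_js_{j+1})/2.
\]
The second conjugation in Lemma \ref{lem:group}(a) now gives
\eqref{eq:double}.

Next we compute $U_n$. We have $\xi^n=64^n\sum_w w\,d_w\mathsf X_w$. Here $w$
runs over the positive words of length $n$, and $d_w$ runs over the minimal
idempotents of the group ring of $\langle t_1,\dots,t_n\rangle$. Elements of
degree zero commute with the $d_w$. Therefore
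\[
a_n=2^{12n+6}\sum_w d_w\alpha_w\mathsf X_w^T\mathsf a\mathsf X_w,
\]
and $U_n$ is defined over a finite $2$-group.

Put $P=\frac12(1+\beta)\diag(1_{24},0)$. Reduce $U_n$ along the vectors
$(0,x')$ with $Px'=0$, and split off the invertible block $b$. Up to scaling
by squares in $R$, the result is
\[
h\oplus(64Pa_nP-h)\quad\text{on two copies of the image of }
\var(1-e_0)(1-e_1)P.
\]
By \eqref{eq:oracle}, $(1+\beta)\alpha_w(1+\beta)\var=0$ unless
$w\in\mathcal W$. Hence $64Pa_nP$ vanishes here unless $n=2^i-1$ with
$i\in I$. In that case it equals
$\sqrt{y(w_i)}\,d_{w_i}\alpha_{w_i}\Psi(w_i)$, and $\alpha_{w_i}$ commutes
with $\beta$. Lemma \ref{lem:aut}(1) shows that $U_n$ is always nonsingular.
As $h$ has signature $8$, we get
$\sign_{(2)}U_n=16\cdot2^{-5}\cdot2^{-n}$ for these $n$, and
$\sign_{(2)}U_n=0$ otherwise.

Finally $|\sign_{(2)}A_n|\leq2r$. Iterating \eqref{eq:double} gives
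$\sign_{(2)}A_0=\sum_n2^{-n}\sign_{(2)}U_n$, which is \eqref{eq:sign}.
\end{proof}

\subsection{Passing to the invariants of a finite group}\label{s15}

Consider an oriented graph without oriented cycles, whose edges are labelled
by group elements with signs. Assign distinct vertices to the row and column
indices of a matrix $S$. The graph \emph{computes} $S$ if each entry $S_{ij}$
is the sum, over the paths from row $i$ to column $j$, of the products of the
labels. The \textbf{size} of $S$ is the least number of vertices and edges in
such a graph.

The size of a sum, a product or a block matrix is at most a universal
constant times the sum of the sizes of its terms, however many there are. By
its binary expansion, an integer $m$ has size $O(\log(2+|m|))$.

\begin{prop}\label{prop:compress}
Let $n\geq4$ be a power of $4$, and put $q=\sqrt n\,2^{n/2}$. There are a
subgroup $L\cong(\Z/q)^2$ of $\V$ commuting with $z'$, a square matrix $S$
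over $\Z[\Lambda\times\langle z'\rangle]$, and a form $u$ of finite type,
such that
\[
\lambda_0\approx\big(H+q^2(S+S^*)\big)P_L\oplus u.
\]
The order of $S$ is divisible by $4$, and its size is at most $Cn^C$.
\end{prop}

\begin{proof}
Let $E$ be the Heisenberg group generated by $L=(\Z/q)^2$, its dual $L'$, and
a central element $c$ of order $q$, with $[l',l]=c^{\langle l',l\rangle}$.
Embed it in $\V$ with $c^{q/2}=z'$. The sum of the elements of any nontrivial
subgroup of $\langle c\rangle$ kills $\var$. It follows that the $q^2$
idempotents $\var l'P_Ll'^{-1}$, $l'\in L'$, are orthogonal with sum $\var$.
So $A_0\cong(A_0P_L)^{\oplus q^2}$.

All the coefficients used to prove \eqref{eq:double} commute with $E$. We may
thus multiply that relation by $P_L$. Since $q^2=n2^n$, using it $n$ times
gives
\[
\lambda_0\approx(A_nP_L)^{\oplus n}\oplus u,
\]
with $u$ of finite type.

Put $\zeta=c^{q/n}$. By Lemma \ref{lem:group}(b), we may replace $\xi$ by
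$\zeta^j\xi$ in the $j$th copy of $A_nP_L$, for $0\leq j<n$. This does not
change $a_n$ or $b$. On the image of $\var$ the matrix
$n^{-1/2}(\zeta^{jl})$ is unitary, and conjugates $\diag(\zeta^j)$ to the
cyclic permutation matrix $\Pi$ with $\Pi_{j,j+1}=1$. The sum of the $n$
copies is therefore $P_L$ times
\[
\var\begin{pmatrix}(1-e_1)a_n&(1-e_0\xi\Pi)^*\\
1-e_0\xi\Pi&(1-e_0)b\end{pmatrix}.
\]

Rescale the first coordinate by $\diag(2^{-n}4^{-j})$ and the second by its
inverse, and add $(1-\var)H$. Both diagonal blocks become integral and
divisible by $4^n$, because $a_n$ is divisible by $2^{10n+6}$. The matrix
$\var e_0\xi\Pi$ acquires the integral entry $x=\var e_0\xi/4$ along the
superdiagonal, and the entry $4^nx$ in the corner. Let $\mathsf n$ be the
superdiagonal part, which is nilpotent. Apply $(1-\mathsf n)^{-1}$ to the
first coordinate. We obtain $H+4^nS_1$, with $S_1$ integral and Hermitian.

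The matrix $S_1$ is given by sums and products with polynomially many terms
in $n$. Each term is one of finitely many fixed integral matrices, such as
$\xi/32$, or a power $2^l$ with $0\leq l\leq Cn$. Since $2q^2$ divides $4^n$,
we can take $S=4^nS_1/(2q^2)$, of order $2rn$.
\end{proof}

\section{Surgery with small volume}\label{s2}

Section \ref{s21} fixes the manifold $S^1\times Y$. Section \ref{s22}
describes the modifications that we allow and the volume they require. We
construct them from torus bundles in Section \ref{s23} and from torus knots
in Section \ref{s24}.

\subsection{The initial manifold}\label{s21}

Let $K_0=S^1\times(S^1\vee S^1)$, with loops $c,x_1,x_2$. Attach a $2$-cell
along $c^{-1}[x_1,x_2]$ to obtain a complex $K$. Its fundamental group is the
integral Heisenberg group.

\begin{lemma}\label{lem:hyp}
There are a closed oriented $8$-manifold $X$ with $\sign X\neq0$ and
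$\pi_1X=\langle x_1,x_2\rangle$, a parallelizable $10$-dimensional regular
neighbourhood $T_K$ of $K$, a closed simply connected $10$-manifold $M_0$,
and an embedding
\[
S^1\times X\times[0,1]\subset\operatorname{int}(T_K\#M_0)
\]
that induces the natural map $\pi_1K_0\to\pi_1K$.
\end{lemma}

\begin{proof}
We use string bordism, whose classifying space $BO\langle8\rangle$ is
$7$-connected. Let $X_0$ be a closed $3$-connected almost parallelizable
$8$-manifold of nonzero signature \cite{KM63}. Put
$X=X_0\#2(S^1\times S^7)$. The natural map $S^1\times X\to K_0$ is
$4$-connected, and it is bordant to $S^1\times X_0\to S^1$. Over $K$ the
latter bounds the product of $X_0$ with a framed punctured torus, since $c$
is a commutator. By surgery below the middle dimension,
$S^1\times X=\partial W$ with $W\to K$ a $5$-connected map.

The double $DW$ then has a $5$-connected map to
$K\cup_{K_0}K\simeq K\vee S^2$. Its bordism class is killed by the folding map
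to $K$, which collapses $S^2$. This class is therefore represented by a map
$M_0\to S^2$, which we make $5$-connected. Embed $K$ in the interior of one
copy of $W$ by lifting its identity map. Its regular neighbourhood $T_K$ is
parallelizable.

Kreck's theorem \cite[Th.~2]{Kr99} applies to compact string $10$-manifolds
with $5$-connected maps to a common finite complex. If two of them are bordant
relative to the boundary, they become diffeomorphic after adding copies of
$S^5\times S^5$, compatibly with the maps on $\pi_1$. Apply this to
$DW\setminus\operatorname{int}T_K$ and $(-T_K)\#M_0$. The first contains a
collar of $S^1\times X$. Absorbing the copies of $S^5\times S^5$ into $M_0$
and reorienting $T_K$ gives the lemma.
\end{proof}

Let $Y_1$ be the boundary of a regular neighbourhood of $\mathcal K$ in
$\R^{11}$. Set
\[
Y=Y_1\#M_0,\qquad N_0=S^1\times Y,
\]
so that $\pi_1N_0=\pi$. We denote by $\theta\in\R/\Z$ the coordinate on the
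first factor.

The manifold $Y_1$ is stably parallelizable, and $Y_1\to\mathcal K$ is
$7$-connected. Immersion theory and general position therefore have the
following consequence. Any finite collection of compact parallelizable
$10$-manifolds with handles of index at most $3$, each given with a map to
$\mathcal K$, embeds disjointly in $Y_1$ in the given homotopy classes. If
$T_K$ is among them, we place the ball used for the connected sum inside it.
Then $T_K\#M_0$ and the other manifolds lie disjointly in $Y$.

\subsection{Moves and their cost}\label{s22}

\begin{defn}
A \textbf{move} consists of a compact submanifold $T\subset Y$ of codimension
zero and a degree one normal cobordism, relative to the boundary, from the
identity of $S^1\times T$ to a map $Z\to S^1\times T$. We require the map on
the cobordism to be $6$-connected. We also require its homology kernel with
coefficients in $\Z\pi$ to be free and concentrated in degree $6$, with
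intersection matrix invertible modulo $2$. This even matrix is the
\textbf{form} of the move. To perform the move is to replace $S^1\times T$ by
$Z$.

The move has \textbf{cost} at most $v$ if $Z$ has a metric of volume at most
$v$ with the following properties. A collar of width one has a product metric
$ds^2+d\theta^2+g_{\partial T}$. After this collar is extended to a
half-cylinder, $|\sec|\leq C_0$ and the $\pi$-covering has injectivity radius
at least $1/C_0$.
\end{defn}

Here $C_0$ is a fixed constant, large enough for the two constructions below.
Under a curvature bound, a lower bound on the injectivity radius is
equivalent to a lower bound on the volumes of unit balls \cite{CGT82}. We can
therefore verify it by local bi-Lipschitz comparison.

\begin{lemma}\label{lem:metric}
Perform finitely many disjoint moves, of total cost at most $v>0$. The
resulting manifold has a metric with $|\sec|\leq C$ and volume at most $Cv$,
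whose $\pi$-covering has injectivity radius at least $1/C$.
\end{lemma}

\begin{proof}
Let $T$ be the union of the supports. Extend $g_{\partial T}$ to any metric
$g'$ on $Y\setminus\operatorname{int}T$ that is a product near the boundary.
Choose $\ell\geq1$ so large that $\ell^2g'$, extended by a half-cylinder, has
$|\sec|\leq1$ and injectivity radius at least $1$. On
$S^1\times(Y\setminus\operatorname{int}T)$ use
$\epsilon^2d\theta^2+\ell^2g'$. Join this to the given metrics by a neck
\[
ds^2+\phi(s)^2d\theta^2+\psi(s)^2g_{\partial T}.
\]
On the first part of the neck, $\psi=1$ and $\phi$ decreases exponentially
from $1$ to $\epsilon$. On the second, $\phi=\epsilon$ and $\psi$ increases
from $1$ to $\ell$. We smooth these functions so that the first two
derivatives of their logarithms are universally bounded.

The curvature is then bounded. The coordinate $\theta$ unwraps to $\R$ in the
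covering, so $\phi$ does not affect the injectivity radius bound there. The
first part of the neck has volume at most $C\vol(\partial T)\leq Cv$. The
second part and the exterior have volume tending to zero with $\epsilon$.
\end{proof}

\subsection{Torus bundles}\label{s23}

\begin{prop}\label{prop:torus}
Let $q\geq2$ be a power of $2$ and $L\cong(\Z/q)^2$ a subgroup of $\V$.
Suppose that $G'\subset G$ acts on $L$ by conjugation through a character
$o:G'\to\{\pm1\}$. Let $S$ be a square matrix over $\Z G'$, of order $4m$ and
size at most $\kappa$. Then there is a move of cost at most
$C\kappa q^{-1}\log q$ whose form $\lambda'$ satisfies
\[
\lambda'\approx\lambda P_L,\qquad\text{where }\lambda=H+q^2(S+S^*).
\]
Its support $T$ is parallelizable with handles of index at most $3$, and
$Z\to S^1\times T$ induces an isomorphism on $\pi_1$.
\end{prop}

\begin{proof}
\emph{Step 1: a skew-Hermitian matrix.}
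Let $\mathbf e_{ab}$ be the matrix units of order $2$. Let
$\Delta\subset SL_2(\Z)$ be generated by $M_1=1+q\mathbf e_{12}$ and
$M_2=1+q\mathbf e_{21}$. On $\Z[G'\times\Delta]$ define
\[
\varrho_0(g,M)=g,\qquad\varrho_1(g,M)=o(g)\,g\otimes M.
\]
The elements $(M_1-1)(M_2-1)$, $(M_2-1)(M_1-1)$, $q(M_1-1)$ and $q(M_2-1)$
are killed by $\varrho_0$, and $\varrho_1$ takes them to the four matrices
$q^2\mathbf e_{ab}$. Let $J_{2l}$ be the standard symplectic matrix, and put
$\mathbf J=1_{2m}\otimes J_2$. A signed permutation identifies $H$ with
$J_{2m}\otimes J_2$. We obtain a matrix $S'$ of order $2m$ with
$\varrho_0(S')=0$ and $\mathbf J\varrho_1(S')=q^2S$. For
$\sigma=J_{2m}+S'-S'^*$ this gives
\begin{equation}\label{eq:rho}
\varrho_0(\sigma)=J_{2m},\qquad\mathbf J\varrho_1(\sigma)=\lambda.
\end{equation}

The matrix $S'$ is computed by a graph of size $O(\kappa\log q)$, with labels
in $\pm(G'\times\{1,M_1,M_2\})$. Splitting vertices, we may assume that it has
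valence at most $3$. Then $S'=\mathsf u(1-\mathsf n)^{-1}\mathsf v$, where
$\mathsf n$ is the nilpotent adjacency matrix and $\mathsf u,\mathsf v$ select
rows and columns. Write $J_{2m}=J_+-J_+^T$ with $J_+$ strictly upper
triangular, and put
\[
\mathsf B=\begin{pmatrix}J_+&\mathsf u&0\\0&0&0\\
\mathsf v&\mathsf n-1&0\end{pmatrix}.
\]
The reduction of $\mathsf B-\mathsf B^*$ along the third coordinate is
$\sigma$. Let $\mathcal G$ have one vertex for each index of $\mathsf B$ and
one labelled edge for each of its monomials. It has bounded valence and
$O(\kappa\log q)$ vertices and edges. If it is disconnected, we carry out the
construction on each component.

\emph{Step 2: the cobordism.}
Thicken $\mathcal G$ to an orientable $8$-dimensional handlebody
$\mathcal N$, and put $B_0=S^1\times\mathcal N$. Take a trivial framed
$4$-sphere over each vertex. For each edge, push a finger of one sphere along
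the $1$-handle and once through the other sphere, with the sign of the label.
Attach $5$-handles along the resulting link. This is Wall's realization
\cite[Th.~5.8]{Wa99}, whose construction does not require nonsingularity. It
gives a normal cobordism, relative to the boundary, from $B_0$ to a manifold
$B$ with the same fundamental group. Its kernel is free and lies in degree
$5$. The labels take its intersection matrix to $\mathsf B-\mathsf B^*$.

Let $T\to\mathcal N$ be the flat bundle with fibre $\R^2/q^{-1}\Z^2$ and
holonomy $o(g)M$ along an edge labelled $\pm(g,M)$. It is parallelizable and
has handles of index at most $3$. Map the fibre lattice onto
$q^{-1}\Z^2/\Z^2=L$, and map each edge to its label $g$. Since $M\equiv1$
modulo $q$, this defines a homomorphism $\pi_1T\to G$. By Lemma
\ref{lem:group}(d), it is induced by an embedding $T\subset Y$. Pull the
torus bundle back to the cobordism. We get a $5$-connected normal cobordism
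$W$ from $S^1\times T$ to a torus bundle $Z\to B$.

With coefficients in $\Z\pi$, the homology of the fibre is
$\Z[L\backslash\pi]\otimes H_j(T^2)$. The monodromy acts through $\varrho_0$
for $j=0,2$ and through $\varrho_1$ for $j=1$. Thus $K_{5+j}(W)$ and
$K_{5+j}(W,Z)$ are sums of these modules, and the map between them is
$\mathsf B-\mathsf B^*$. By \eqref{eq:rho} it is bijective for $j=0,2$. For
$j=1$ it is bijective modulo $2$, and hence injective with uniquely
$2$-divisible cokernel. So $K_*(Z)$ is concentrated in degree $5$ and is
uniquely $2$-divisible.

Make $W$ $6$-connected by surgery on $5$-spheres, and call the result $W'$.
By duality $K_*(W')$ is stably free and concentrated in degree $6$. Adding
copies of $S^6\times S^6$ makes it free. Its matrix $\lambda'$ is injective
with cokernel $K_5(Z)$, so it is invertible modulo $2$.

To compute $\lambda'$, invert $2$. The modules $K_{5+j}(W)$ become
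projective, and $K_7(W)=K_5(W)^*$. Intersections in $K_6(W)$ are products of
intersections in the base and in the fibre. By \eqref{eq:rho}, its form is
$\approx\pm q^2\lambda P_L\cong\pm\lambda P_L$. We fix the sign by replacing
$\mathsf B$ with $-\mathsf B$ if necessary. Let $\Phi$ be the free module on
the surgery spheres, and $\Phi'=\ker(\Phi\to K_5(W))$. If $W^\circ$ is the
complement of these spheres, there are exact sequences
\[
0\to\Phi'^*\to K_6(W^\circ)\to K_6(W)\to0,\qquad
0\to K_6(W^\circ)\to K_6(W')\to\Phi'\to0.
\]
Here $\Phi'^*$ is spanned by the meridian spheres, and the last map is
intersection with them. So $K_6(W)$ is the reduction of $K_6(W')$ along
$\Phi'^*$. This proves $\lambda'\approx\lambda P_L$.

\emph{Step 3: the metric.}
Place each clasp of the link in a vertex block. As the valence is bounded,
$B$ is then glued along standard faces from vertex blocks in a fixed finite
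list, and from edge blocks that are products of a fixed manifold with an
interval. Fix metrics on these models that are products near the faces and
have the required form along $\partial B=S^1\times\partial\mathcal N$. Give
each edge block length $q$.

Over the vertex blocks use the standard flat fibre metric $|dx|^2$. Over an
edge use $|M(s)\,dx|^2$, for $0\leq s\leq q$. Here $M(s)$ is a path of
unitriangular matrices from $1$ to $M$, constant near its ends, with first
and second derivatives universally bounded. These metrics glue, and
$M'(s)M(s)^{-1}=M'(s)$, so the curvature is bounded. In the $\pi$-covering
the fibres become $\R^2/\Z^2$. After an integral shear their metrics lie in a
fixed compact family, which bounds the injectivity radius from below.
Finally $\vol B\leq C\kappa q\log q$, and each fibre has area $q^{-2}$. The
bound on the cost follows.
\end{proof}

\subsection{Torus knots}\label{s24}

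\begin{prop}\label{prop:knot}
Let $\delta>0$, and let $O\subset\R/\Z$ be a nonempty open set. There is a
move of cost at most $\delta$ whose form $u$ has finite type and satisfies
$\sign_{(2)}u\in O$ modulo $\Z$. Its support is $S^1\times X\times[0,1]$,
inside a copy of $T_K\#M_0$ in $Y$. Performing any number of parallel copies
of it leaves the fundamental group unchanged.
\end{prop}

\begin{proof}
Let $p,p'>1$ be odd and coprime, put $d=pp'$, and let $q$ be a power of $2$.
Map $\pi_1K$ onto the Heisenberg group $E$ over $\Z/q$, embedded in $\V$. The
image of $c$ has order $q$. Embed $T_K\#M_0$ accordingly, and let $T$ be the
collar of Lemma \ref{lem:hyp}. Then
\[
S^1\times T=\Sigma_0\times S^1_c\times X,
\]
where $\Sigma_0$ is an annulus. In $\Sigma_0\times S^1_c$ replace a solid
torus $D^2\times S^1_c$ by the exterior of the $(p,p')$ torus knot, with
meridian $c$ and longitude $\partial D^2$. Call the result $Z^3$, and put
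$Z=Z^3\times X$.

\emph{Step 1: topology.}
For all parallel copies, choose the discs $D^2$ to miss one level
$\{\theta_0\}\times Y$. The relation $c=[x_1,x_2]$ holds in that level, so it
survives the replacement. The knot group commutes with $\pi_1X$, and its
image therefore commutes with $c$. As $c$ normally generates the knot group,
that image is cyclic. By van Kampen's theorem, $\pi_1$ is unchanged.

Since $p,p'$ are odd, the knot has determinant $1$ and Arf invariant $0$. Its
zero surgery thus bounds a spin $4$-manifold $W^4$ over $S^1$. This manifold
is parallelizable, and gives a normal cobordism, relative to the boundary,
from the solid torus to the knot exterior. Multiply by $X$, extend by the
identity, and make the cobordism $6$-connected.

The knot is fibred. Its monodromy $\varphi$ acts on the first homology of the
page with $\varphi_*^d=1$ and $1-\varphi_*$ invertible. Now $1-c\varphi_*$
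divides $1-\varphi_*^q$, which divides $1-\varphi_*$ because $q$ is prime to
$d$. By the Wang sequence, the homology kernel of $Z$ vanishes with
coefficients in $\Z E$. After stabilization we therefore have a move, and its
form $u$ is induced from a nonsingular form over $\Z E$.

\emph{Step 2: the signature.}
Split the regular representation of $E$ by the eigenvalues $\zeta$ of $c$.
For $\zeta^q=1$, the $\zeta$-twisted signature of $W^4$ is
$\sign W^4\pm\sigma(\zeta)$, where $\sigma$ is the Levine--Tristram signature
of the knot and the sign depends only on conventions; see \cite{COT04}. A
flat unitary bundle multiplies $\sign X$ by its rank. The product formula
gives
\[
\sign_{(2)}u\equiv\pm\frac{\sign X}{q}\sum_{\zeta^q=1}\sigma(\zeta)
\pmod\Z.
\]
As $q\to\infty$, the average of $\sigma$ tends to its mean over the circle.
By \cite{BO10}, this mean is
\[
-\tfrac13\big(p-\tfrac1p\big)\big(p'-\tfrac1{p'}\big).
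\]
For $p$ a power of $3$, it equals $p'/(3p)+O(p/p')$ modulo $\Z$. Take $p$
large, and then let $p'\to\infty$ through odd integers in a suitable residue
class modulo $3p$. In this way we find arbitrarily large $d$ such that
$\sign_{(2)}u\in O$ for all large $q$.

\emph{Step 3: the metric.}
The manifold $Z^3$ is the mapping torus of $\varphi$, extended by the
identity, on the surface $\Sigma$ obtained from $\Sigma_0$ by replacing $D^2$
with the page. The monodromy of a torus knot is periodic outside a collar of
the boundary, and on that collar it twists by the fraction $\pm1/d$. Make the
collar a flat cylinder $\R/\Z\times[0,1+q/d]$, on which
\[
\varphi(x,s)=(x+\tau(s),s),\qquad |q\tau'|+|q\tau''|\leq C.
\]
Here $\tau$ goes from $0$ to $\pm1/d$ and is constant near the ends.

Extend this to a metric on $\Sigma$, invariant outside the cylinder, with
universal bounds on the curvature and the injectivity radius. On the periodic
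part, this is done by enlarging any invariant metric and then narrowing its
boundary to length $1$ along a cusp. The area outside the cylinder is a
number $a(p,p')$ independent of $q$.

On $\Sigma\times[0,1/q]$ use the product metric outside the cylinder, and
\[
dt^2+ds^2+\big(dx+qt\,\tau'(s)\,ds\big)^2
\]
on it. This descends to the mapping torus and has bounded curvature. The
$\pi$-covering factors through the $q$-fold cyclic covering, in which $t$ has
period $1$. There the metric is, locally and uniformly, bi-Lipschitz to a
product, so the injectivity radius is bounded from below. Multiplying by a
fixed metric on $X$, we get cost at most
\[
C\big(1/d+(1+a(p,p'))/q\big).
\]
It remains to choose first $d$ and then $q$ large.
\end{proof}

\section{The limiting $\eta$-invariant}\label{s3}

Section \ref{s31} gives a criterion for two manifolds obtained from $N_0$ to
be $h$-cobordant. In Section \ref{s32} we apply it to the moves of Section
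\ref{s2}.

\subsection{From forms to $h$-cobordisms}\label{s31}

Ranicki \cite[\S4]{Ra79} proved that passing from $\Z\pi$ to $\Q\pi$ is an
isomorphism on quadratic $L$-groups modulo $8$-torsion, for matching
decorations. By the Rothenberg sequences, a change of decoration has kernel
of exponent $2$. Hence the kernel of $L_0^h(\Z\pi)\to L_0^p(\Q\pi)$ is killed
by an integer $\nu_0>0$ that does not depend on $\pi$. Fix a positive integer
$\nu$ divisible by $4\nu_0$ and by the order $992$ of the group of homotopy
$11$-spheres \cite{KM63}.

\begin{lemma}\label{lem:glue}
Let $\lambda,\lambda'$ be even matrices over $\Z\pi$, invertible modulo $2$.
Suppose that $\lambda\oplus u\approx\lambda'\oplus u'$, where $u,u'$ have
finite type and $f_u=f_{u'}$. Then $\lambda^{\oplus\nu}$ and
$\lambda'^{\oplus\nu}$ become isometric over $\Z\pi$ after adding free
hyperbolic forms.
\end{lemma}

\begin{proof}
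Put $\mathcal A=\Z\pi$, and let $\widehat{\mathcal A}$ be its $2$-adic
completion. Inside $\widehat{\mathcal A}[1/2]$ we have
$\widehat{\mathcal A}\cap R\pi=\mathcal A$. Let $l,l'$ be the orders of
$\lambda,\lambda'$. Both matrices are invertible over $\widehat{\mathcal A}$.
Over $\mathcal A$ they are injective with uniquely $2$-divisible cokernels.
The given isometry over $R\pi$ therefore identifies these cokernels. Put
\[
D=\{(x,x')\in\mathcal A^l\oplus\mathcal A^{l'}:[x]=[x']\}.
\]
The second projection is onto with kernel $\lambda\mathcal A^l$, so $D$ is
free. Also $D\otimes\widehat{\mathcal A}=\widehat{\mathcal A}^{l+l'}$. Let
$v$ be the restriction of $\lambda^{-1}\oplus-\lambda'^{-1}$ to $D$. It is
even and nonsingular over $\widehat{\mathcal A}$.

Make the same construction over $R\pi$ with the two stabilized forms. They
are isometric, so we may call both $\psi$. On pairs $(x,x+\psi t)$ the form
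$\psi^{-1}\oplus-\psi^{-1}$ has matrix
$-\left(\begin{smallmatrix}0&1\\1&\psi\end{smallmatrix}\right)$, which is
hyperbolic over $R\pi$. On the other hand, it is the sum of
$v\oplus u\oplus-u'$ and a hyperbolic form. Thus $v$ is defined and
nonsingular over $R\pi$ as well. It follows that $v$ is even and nonsingular
over $\mathcal A$, and that $[v]=[u']-[u]$ over $\Q\pi$. By Lemma
\ref{lem:finite}(2) and the choice of $\nu$, the form $v^{\oplus\nu}$ is
stably hyperbolic over $\mathcal A$.

Finally, reduce $v\oplus\lambda'$ along the vectors $((0,\lambda't),t)$. Their
orthogonal complement consists of the vectors $((\lambda x,\lambda't),t)$, so
the reduction is $\lambda$. Hence $v\oplus\lambda'\cong\lambda\oplus H$.
Taking $\nu$ copies finishes the proof.
\end{proof}

We say that a matrix $\lambda$ \textbf{presents} a closed manifold $N$ if
there is a $6$-connected degree one normal cobordism from the identity of
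$N_0$ to a $\pi_1$-isomorphism $N\to N_0$, whose kernel is free and
concentrated in degree $6$, with intersection matrix $\lambda$. By Wall's
realization, every even matrix presents some manifold.

\begin{lemma}\label{lem:hcob}
If two matrices become isometric over $\Z\pi$ after adding free hyperbolic
forms, then any manifolds $N,N'$ that they present are $h$-cobordant over
$N_0$.
\end{lemma}

\begin{proof}
Add copies of $S^6\times S^6$ to the two cobordisms $W,W'$, so that their
kernels $P,P'$ are isometric. Put $U=W\cup_{N_0}(-W')$. The graph
$D\subset P\oplus P'$ of the isometry is free and isotropic. In this
dimension the self-intersection form is determined by the intersection form,
because $a+\bar a=0$ in $\Z\pi$ implies $a=b-\bar b$ for some $b$. By
\cite[Th.~5.2]{Wa99}, we can do surgery on a basis of $D$. This gives a
cobordism $U'$ between $N$ and $N'$ with fundamental group $\pi$.

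The homology of $(U,N)$ with coefficients in $\Z\pi$ lies in degree $6$, and
there is an exact sequence $0\to P^*\to H_6(U,N)\to P'\to0$. The homology of
$(U',N)$ is that of the complex
\[
D\longrightarrow H_6(U,N)\longrightarrow D^*.
\]
The induced maps $D\to P'$ and $P^*\to D^*$ are bijective, so this complex is
acyclic. By duality, $U'$ is an $h$-cobordism.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{s32}

Fix a manifold $N$ presented by $\lambda_0^{\oplus16\nu}$, with cobordism
$W$.

\begin{prop}\label{prop:small}
For every $\delta>0$, some manifold $h$-cobordant to $N$ over $N_0$ has a
metric with $|\sec|\leq C$ and volume at most $C\delta$, whose $\pi$-covering
has injectivity radius at least $1/C$.
\end{prop}

\begin{proof}
Apply Propositions \ref{prop:compress} and \ref{prop:torus} with $n$ large.
We get a move of cost at most $\delta$, whose form $\lambda_1$ satisfies
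\[
\lambda_0\approx\lambda_1\oplus u_1,
\]
with $u_1$ of finite type. Choose $j_0$ so that
$\sum_{j>j_0}j^22^{-j}\leq\delta$. Proposition \ref{prop:knot} gives a move of
cost at most $\delta$, with form $u_2$, and an integer $m$, such that
\[
f=f_{u_1}-f_{u_2}-m\in\mathcal M\quad\text{satisfies}\quad
0<f(0)<4^{-j_0}.
\]

We now realize $16f$ by torus bundles. Write $f(0)$ as a finite sum
$\sum_{j>j_0}m_j4^{-j}$ with $0\leq m_j\leq3$, and take subgroups
$L_j\cong(\Z/2^j)^2$ of $\V$. By \eqref{eq:Theta} and Proposition
\ref{prop:torus}, there is a move of cost at most $Cj^22^{-j}$ with form
$\approx\Theta_{2^j}P_{L_j}$. The function of this last form is $16f_{L_j}$.
We take $m_j$ such moves for each $j$, at total cost at most $C\delta$.

The remainder $f'=f-\sum m_jf_{L_j}$ vanishes at $0$. By Lemma
\ref{lem:finite}(1), it is a finite sum $\sum\pm f_E$. For $L=(\Z/q)^2$, all
elements of $L\rtimes\{\pm1\}$ outside $L$ are involutions. So
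$2f_{L\rtimes\{\pm1\}}-f_L$ is $0$ at $t=0$ and $1$ elsewhere. Consequently,
for every power $q$ of $2$,
\begin{equation}\label{eq:free}
f'=\sum\pm\big(2f_{E\times(L\rtimes\{\pm1\})}-f_{E\times L}\big).
\end{equation}
Each group here has the form $L\rtimes E'$, where $E'$ acts by signs and does
not depend on $q$. Embed it in $\V$, and apply Proposition \ref{prop:torus} to
\[
H\pm P_{E'}\big(\Theta_{q|E'|}-H\big).
\]
We get a move with form $\approx\pm\Theta_{q|E'|}P_{L\rtimes E'}$. Its cost is
$O_{E'}(q^{-1}\log^2q)$. The number of terms in \eqref{eq:free} is fixed, so
for large $q$ these moves cost at most $\delta$ in total. Together with the
preceding ones, they have total form $\approx u_3$, where $u_3$ has finite
type and $f_{u_3}=16f$.

Add $16$ copies of each of the first two moves, and let $\lambda'$ be the sum
of all the forms. Put
$\lambda=\lambda_0^{\oplus16}\oplus E_8^{\oplus(-2m)}$. Then
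\[
\lambda\oplus u_2^{\oplus16}\oplus u_3\approx
\lambda'\oplus u_1^{\oplus16}\oplus E_8^{\oplus(-2m)}.
\]
The forms added to $\lambda$ and to $\lambda'$ both have function
$16(f_{u_1}-m)$. Thus Lemma \ref{lem:glue} applies.

Perform $\nu$ copies of this whole collection of moves, with disjoint supports
as in Section \ref{s21}. The fundamental group is unchanged, so the resulting
manifold $N'$ is presented by $\lambda'^{\oplus\nu}$. Each summand $\pm E_8$
changes a presented manifold by a connected sum with the Milnor sphere. Since
$992$ divides $\nu$, the matrix $\lambda^{\oplus\nu}$ presents $N$ itself. By
Lemmas \ref{lem:glue} and \ref{lem:hcob}, $N'$ is $h$-cobordant to $N$. Lemma
\ref{lem:metric} supplies the metric.
\end{proof}

For $k\geq4$, put
\[
Q=\big(2\,\mathbb{CP}^2\#2(S^1\times S^3)\big)\times(\mathbb{CP}^2)^{k-4},
\qquad M=N\times Q.
\]
Then $\chi(Q)=0$, $\sign Q=2$ and $\dim M=4k-1$. Taking the product with $Q$
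multiplies Whitehead torsion by $\chi(Q)$ \cite{KS65}. By the $s$-cobordism
theorem, $N'\times Q$ is therefore diffeomorphic to $M$ for every $N'$ in
Proposition \ref{prop:small}, compatibly with the $\pi$-coverings. Transport
the product metrics to $M$, rescale them by one fixed constant, and let
$\delta\to0$. We obtain metrics $g_j$ that satisfy \eqref{eq:bcg}, with the
injectivity radius bound holding already on the $\pi$-covering. By Theorem
\ref{thm:CG}, $\eta(M,g_j)$ tends to the invariant $\rho(M)$ of that covering.

The signature theorem and its $L^2$ version \cite{CG85b,LS03} express $\rho$
of a boundary, up to a universal sign, as the $L^2$-signature of the filling
minus its ordinary signature. Apply this to $W\times Q$. Reflection in
$\theta$ shows that $\rho(N_0\times Q)=0$. The augmentation takes $\lambda_0$
to $H$, so $\sign W=0$. By \eqref{eq:sign},
\[
\rho(M)=\pm2\sign_{(2)}W=\pm64\nu\sum_{i\in I}4^{-2^i}.
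\]
Choosing the orientation of $M$ suitably, we obtain Theorem \ref{thm:main}
with $m_0=64\nu$. \qed

\end{document}
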